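\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Sal}{\operatorname{Sal}}
\newcommand{\tSal}{\widetilde{\operatorname{Sal}}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\od}{\widehat\Sigma}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Polynomial isoperimetric inequalities for Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
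We show that the Dehn function of every Artin group is bounded by a polynomial. We also show that Lipschitz spheres of any dimension in the universal cover of the Salvetti complex bound balls with polynomially controlled Lipschitz constant. This is a quantitative form of the $K(\pi,1)$-conjecture. The proof rests on a monotonicity property of the Dunkl metrics on reflection arrangement complements.
\end{abstract}

\section{Introduction}

\subsection{Background and summary}
Let $(W,S)$ be a Coxeter system with $S$ finite and arbitrary labels $m_{st}\in\{2,3,\dots,\infty\}$. Its \emph{Artin group} $A$ is generated by $S$, subject to the relations $sts\cdots=tst\cdots$ with $m_{st}<\infty$ letters on each side. This presentation is the $2$-skeleton of a finite complex $\Sal$, the \emph{Salvetti complex} \cite{Sal}. The $K(\pi,1)$-conjecture asserts that the universal cover $\tSal$ is contractible.

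Deligne proved the conjecture for finite $W$ \cite{Del}, and Paolini and Salvetti for affine $W$ \cite{PS}. Charney and Davis approached it through non-positive curvature \cite{CD}. Huang developed a combinatorial version of this approach \cite{Hua}, which was continued in \cite{HP,HodaH}. Proofs of the full conjecture and of the parabolic intersection conjecture appeared in September 2026 \cite{O1,O3}.

Contractibility says that every sphere bounds a ball, but says nothing on the size of the ball. For loops this size is measured by the \emph{Dehn function}, the number of relations needed to reduce a trivial word of length $n$ to the empty word. Such control is one of the main things that non-positive curvature is meant to provide, and Artin groups are expected to have at most quadratic Dehn functions. This is known for spherical type \cite{Cha}, type FC \cite{HO2}, dimension two \cite{HO1}, cyclic type \cite{HH}, and some other classes. It cannot be obtained in general from a geometric action on a $\CAT(0)$ space, since some Artin groups have no such action \cite{O2}. We know of no earlier polynomial bound that holds for all Artin groups.

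\subsection{Filling loops and spheres}

\begin{thm}[=Corollary~\ref{cor:dehn}]\label{thm:A}
The Dehn function of every Artin group is bounded above by a polynomial.
\end{thm}

This is the one-dimensional case of a statement about all spheres.

\begin{definition}
A metric space $Z$ is \emph{polynomially connected} if for each $k\ge0$ there is a polynomial $\mathsf P_k$ such that every $\Lambda$-Lipschitz map $S^k\to Z$ extends to a $\mathsf P_k(\Lambda)$-Lipschitz map $B^{k+1}\to Z$.
\end{definition}

The version with linear $\mathsf P_k$ is Lipschitz connectivity, as in \cite{You}. We give $\tSal$ an $A$-invariant piecewise Euclidean metric.

\begin{thm}[=Theorem~\ref{thm:main}]\label{thm:B}
For every Artin group, $\tSal$ is polynomially connected.
\end{thm}

Theorem~\ref{thm:B} contains the $K(\pi,1)$-conjecture, and its proof uses neither \cite{O1} nor \cite{Del}. Our polynomials have large degree, depending on $W$ and $k$. We do not reach the expected quadratic bound.

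\subsection{Structure of the paper}
Section~\ref{sec:disc} outlines the argument, and Section~\ref{sec:pre} collects preliminaries. Sections~\ref{sec:local}--\ref{sec:shrink} concern finite $W$. We describe the Dunkl metrics near the mirrors in Section~\ref{sec:local}, bound their variation in Section~\ref{sec:ineq}, and deduce curvature and filling properties in Section~\ref{sec:shrink}. In Section~\ref{sec:fill} we pass to arbitrary $W$ and prove Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Discussion of proofs}\label{sec:disc}

\subsection{Pushing a filling off the mirrors}
We fill a sphere first in a $\CAT(0)$ space $X$, the metric completion of the universal cover of an arrangement complement. Points of $X$ can have infinite stabilizers, so this alone gives no useful bound. For instance, the Baumslag--Solitar group $BS(1,2)$ acts on a tree with cyclic stabilizers and has exponential Dehn function.

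What helps is that $X$ is a \emph{product} near each singular stratum. The normal factor is a cone over a space $L_Q$ attached to an irreducible finite parabolic subgroup $Q$. We push the filling off the strata in order of decreasing rank, changing only the $L_Q$-coordinate. There are finitely many steps, and each has polynomial cost provided that $L_Q$ is polynomially connected. So we need two facts about $L_Q$: it is $\CAT(1)$, and it is polynomially connected.

\subsection{Shrinking the links}
Both facts come from one deformation. Couwenberg, Heckman and Looijenga \cite{CHL} constructed flat cone metrics on a finite reflection arrangement complement, with angle $2\pi(1-\kappa)$ around the mirrors, for $\kappa$ in an interval $[0,\kappa_*)$. We show that, after a suitable isotopy, the links of these cones \emph{decrease} with $\kappa$ and collapse at a polynomial rate as $\kappa\to\kappa_*$. Any given null-homotopy therefore becomes short. Bowditch's criterion carries this back to $\kappa=0$, and the rate of collapse gives the polynomial fillings.

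The monotonicity is a bound on the Hessian of the K\"ahler potential. We prove it by writing the potential, on each complex line, as a positive superposition of functions $|t-s|^{2a}$. This step borrows the Fourier criterion for embedding a norm in $L^p$ \cite{Kol}. The positivity is a signature computation of the kind that occurs in the Hodge theory of middle convolution \cite{DS}.

For $\kappa=0$, the $\CAT(0)$ statement in Theorem~\ref{thm:link} is the one conjectured by Allcock \cite{All}; see also \cite{CD,PP}. We use it as a tool and claim no priority for it.

\section{Preliminaries}\label{sec:pre}
The letter $C$ denotes positive constants that may change from line to line.

\subsection{Short loops}
We refer to \cite{BH} for $\CAT(0)$ geometry. The Euclidean cone over a length space $L$ is $\CAT(0)$ if and only if $L$ is $\CAT(1)$. It is locally $\CAT(0)$ away from the apex if and only if $L$ is locally $\CAT(1)$. Call a loop \emph{shrinkable} if it is null-homotopic through loops whose lengths are bounded by a number smaller than $2\pi$.

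\begin{thm}\label{thm:bow}
Let $L$ be a complete, locally $\CAT(1)$ length space.
\begin{enumerate}
\item A shrinkable loop is null-homotopic through loops no longer than itself.
\item If every loop of length $<2\pi$ is shrinkable, then $L$ is $\CAT(1)$.
\end{enumerate}
\end{thm}

For compact $L$ this is due to Bowditch \cite{Bow}. The general case is in the section on the Hadamard--Cartan theorem in \cite[Chapter 9]{AKP}. There a shrinkable loop is shown to be majorized by a convex region of the unit sphere, which gives (1).

\subsection{Davis complexes and Salvetti complexes}\label{subsec:davis}
Let $\Sigma$ be the Davis complex of $W$ with Moussong's $\CAT(0)$ metric \cite{Dav}. Its cells are convex polytopes, and its walls are the fixed sets of reflections. Let $Q$ be a finite parabolic subgroup of $W$, with fixed set $\Sigma^Q$ and essential real reflection representation $V_Q^{\mathbb R}$. We need two facts.
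\begin{enumerate}
\item[(D1)] The set $\Sigma^Q$ is convex. For some $r_0>0$ independent of $Q$, its $r_0$-neighborhood is $Q$-equivariantly isometric to the product of $\Sigma^Q$ and a ball in $V_Q^{\mathbb R}$. Indeed, every cell meeting $\Sigma^Q$ is $Q$-invariant and parallel to the roots of $Q$.
\item[(D2)] There is a continuous map $j_Q:\Sigma\to V_Q^{\mathbb R}$ which, for each reflection of $Q$, sends its wall and the two sides of the wall to its hyperplane and the corresponding sides. To get $j_Q$, embed $\Sigma$ in the Tits cone and project linearly.
\end{enumerate}

The \emph{walls of a cell} $\tau$ are those that meet it. If $x\in\Sigma$ lies on none of them, let $g(\tau,x)$ be the vertex of $\tau$ on the same side as $x$ of each of them. Order the pairs $(\tau,g)$, with $g$ a vertex of $\tau$, by declaring $(\tau',g')\le(\tau,g)$ if $\tau'\subset\tau$ and $g'=g(\tau',g)$. The group $W$ acts freely on the order complex $\od$ of this poset, and $\od/W$ is a subdivision of $\Sal$; see \cite{Sal} and \cite[Section 3]{Hua}.

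\subsection{Dunkl metrics}\label{subsec:dunkl}
From here to the end of Section~\ref{sec:shrink}, $W$ is finite and irreducible. Let $V$ be its complexified reflection representation, with an invariant Hermitian form $h_0$. Hermitian forms are linear in the first variable. For a mirror $H=\ker\alpha_H$, let $P_H$ be the orthogonal projection onto $H^\perp$. Then $\sum_HP_H=c\Id$ for a constant $c\ge1$, and $c>1$ if $\dim V\ge2$. On $M=V\setminus\bigcup H$ put
\[
\omega=\sum_H\frac{d\alpha_H}{\alpha_H}\otimes P_H,\qquad B(u,v)=\omega(u)v,\qquad \nabla=\nabla^\kappa=d-\kappa\omega .
\]
The tensor $B$ is symmetric, and $B(x,v)=cv$ for the Euler field $x$. We set
\[
\kappa_*=1/c,\qquad a=a(\kappa)=1-\kappa c .
\]

\begin{thm}[{\cite[Sections 2 and 3]{CHL}}]\label{thm:chl}
The connection $\nabla^\kappa$ is flat and torsion free. There are $W$-invariant $\nabla^\kappa$-parallel Hermitian forms $h_\kappa$ on $TM$, starting at $h_0$ and real analytic in $\kappa$ near $[0,\kappa_*]$, with the following properties.
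\begin{enumerate}
\item For $0\le\kappa<\kappa_*$, the form $h_\kappa$ is positive definite. The holonomy representation of $\pi_1(M/W)$ is irreducible and nontrivial.
\item If $\dim V\ge2$, then $h_{\kappa_*}$ is positive semidefinite, with kernel spanned by $x$.
\end{enumerate}
\end{thm}

Let $0\le\kappa<\kappa_*$. We usually drop $\kappa$ from the notation, and a dot means $\partial/\partial\kappa$. The field $e=x/a$ satisfies $\nabla e=\Id$. Put
\[
N=h(e,e),\qquad \psi(u,v)=h(B(u,v),e).
\]
For constant vector fields $v$ on $V$ we have $\partial_vN=h(v,e)$, and therefore
\begin{equation}\label{eq:hess}
\partial_v\bar\partial_vN=h(v,v),\qquad \partial_v\partial_vN=-\kappa\,\psi(v,v).
\end{equation}
The second formula says that the covariant $(2,0)$-Hessian $\nabla^{2,0}N$ vanishes. Differentiating it in $\kappa$ gives the first of the two identities
\begin{equation}\label{eq:psi}
\nabla^{2,0}\dot N=-\psi,\qquad \psi(e,v)=\frac ca\,h(v,e).
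\end{equation}
As forms on $V$, the values of $h$ at $\lambda x$ and at $x$ differ by the factor $|\lambda|^{2a-2}$. Thus $N(\lambda x)=|\lambda|^{2a}N(x)$.

The manifold $(M,h)$ is a Riemannian cone with radius $\sqrt N$. Let $X_\kappa$ be the metric completion of its universal cover. This is the Euclidean cone over a complete length space $L_\kappa$, the completed universal cover of $\{N=1\}$. If $\dim V=1$, then $L_\kappa$ is a line.

\subsection{A Riesz transform}
Let $0<a<1$, and let $f$ be a smooth function on $\C$ such that $|t|^{-2a}f(t)$ extends smoothly over $\infty$. Define $\cR f(s)$ as the finite part of $\int|t-s|^{-4-2a}f(t)\,d^2t$. This means the constant term, as $\eps\to0$, of the integral over $|t-s|>\eps$.

The operator $\cR$ is the standard intertwining operator for $SL_2(\C)$ \cite[Chapter III]{GGV}. It is pseudodifferential of order $2+2a$ on $\mathbb P^1$, and it is inverted by
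\begin{equation}\label{eq:inv}
f(t)=-\frac{(1+a)^2}{\pi^2}\int_\C|t-s|^{2a}\,\cR f(s)\,d^2s .
\end{equation}
The constant can be checked by multiplying the Fourier transforms of the two kernels. By duality, $\cR$ and \eqref{eq:inv} extend to distributions.

\section{Dunkl metrics near the mirrors}\label{sec:local}
In this section $\dim V\ge2$. Fix $p\in V\setminus\{0\}$. Let $W_1,\dots,W_r$ be the irreducible factors of its stabilizer $W_p$. Write $V=V_0\oplus V_1\oplus\dots\oplus V_r$, where $V_0$ is the fixed space. An index $i\geq1$ marks the objects of Section~\ref{subsec:dunkl} attached to $W_i$ and the same $\kappa$. Since $W$ is irreducible, $c_i<c$. Hence $\kappa c_i<1$ on the \emph{closed} interval $[0,\kappa_*]$.

Let $\nabla'$ be the product of the trivial connection on $V_0$ and the connections $\nabla_i$. The next lemma is the local product structure of \cite{CHL}. We prove it because we need the dependence on $\kappa$.

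\begin{lem}\label{lem:normal}
On a neighborhood of $p$ there are $W_p$-equivariant holomorphic embeddings $F_\kappa$ into $V$, depending holomorphically on $\kappa$ near $[0,\kappa_*]$, which carry $\nabla$ to $\nabla'$ and satisfy $F_\kappa(p)=0$ and $dF_\kappa(p)=\Id$.
\end{lem}

\begin{proof}
Use the coordinate $w=x-p$, with Euler field $E$. Write $\omega=\omega'+\omega''$, where $\omega'$ is the sum over the mirrors through $p$. Then $\nabla'=d-\kappa\omega'$ and $\omega''$ is holomorphic near $p$. The endomorphism $R=\omega'(E)$ is $0$ on $V_0$ and $c_i$ on $V_i$. So $j-\kappa R$ and $j-\kappa\operatorname{ad}R$ are invertible for all integers $j\ge1$.

It follows that the Fuchsian equation
\[
E\cdot G=\kappa[R,G]-\kappa G\,\omega''(E),\qquad G(0)=\Id
\]
has a unique holomorphic solution near $w=0$. This solution is equivariant and holomorphic in $\kappa$. Write $G\nabla G^{-1}=d-\Omega$. The equation says that $\Omega(E)=\kappa R$, so flatness gives $\mathcal L_E\Omega=\kappa[R,\Omega]$. Hence the homogeneous components of $\Omega$ of positive degree vanish. The component of degree zero is $\kappa\omega'$. Thus $G\nabla G^{-1}=\nabla'$.

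Both connections are torsion free, so the $V$-valued form $\beta=(G-\Id)\,dw$ is $\nabla'$-closed. Cartan's formula reads $\nabla'\iota_E+\iota_E\nabla'=\mathcal L_E-\kappa R$. Hence $\sigma=(\mathcal L_E-\kappa R)^{-1}\iota_E\beta$ satisfies $\nabla'\sigma=\beta$. The function $\sigma$ is holomorphic, equivariant, and vanishes to second order at $0$.

We finish with Moser's trick. Put $G_t=\Id+t(G-\Id)$. In a local $\nabla'$-parallel frame, let $\Phi_0$ be a primitive of $dw$ and let $\Phi_t=\Phi_0+t\sigma$. Then $d\Phi_t=G_t\,dw$. So $\Phi_0$ and $\Phi_1$ are affine charts for $\nabla'$ and $\nabla$ respectively. The holomorphic field $-G_t^{-1}\sigma$ is equivariant, so its flow $\varphi_t$ preserves the mirrors. Moreover $\Phi_t\circ\varphi_t=\Phi_0$. Take $F_\kappa=\varphi_1^{-1}$.
\end{proof}

Write $F_\kappa=(y,z_1,\dots,z_r)$. The holonomy of the $i$-th factor is irreducible and nontrivial on $V_i$, and trivial on the other summands. Hence in these coordinates
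\begin{equation}\label{eq:local}
\begin{gathered}
h=q\oplus\bigoplus_i\lambda_ih_i,\qquad e=(y+p/a,\,e_1,\dots,e_r),\\
N=q(y+p/a,\,y+p/a)+\sum_i\lambda_iN_i(z_i).
\end{gathered}
\end{equation}
Here the Hermitian form $q$ on $V_0$ and the numbers $\lambda_i$ depend analytically on $\kappa$. By Theorem~\ref{thm:chl}, $\lambda_i>0$ on $[0,\kappa_*]$, and at $\kappa_*$ the form $q$ is semidefinite with kernel $\C p$. In particular, near a generic point of a mirror, $h$ is comparable to $|dy|^2+|z|^{-2\kappa}|dz|^2$.

Let $Z=\dot F_\kappa\circ F_\kappa^{-1}$, an equivariant holomorphic vector field. Let $\dot N'$ be the $\kappa$-derivative of the last expression in \eqref{eq:local}, with $(y,z)$ fixed. The chain rule gives
\begin{equation}\label{eq:dotN}
\dot N=\dot N'+2\re h(Z,e).
\end{equation}
We write $|\cdot|$ for the norm of the product of a fixed metric on $V_0$ with the metrics $h_i$. Unlike $h$, this metric does not degenerate at $\kappa_*$.

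\begin{lem}\label{lem:bounded}
Near the origin, $|\nabla Z|$ and $|\nabla^2Z|$ are bounded, uniformly for $\kappa\in[0,\kappa_*]$.
\end{lem}

\begin{proof}
By equivariance, $\alpha_H(Z)$ vanishes on $H$, so $\nabla Z$ is holomorphic across the mirrors. For the same reason $[P_H,\nabla Z]$ vanishes on $H$, so $\nabla^2Z$ is holomorphic too. Let $T$ be either tensor. It is $W_p$-invariant.

Near a generic point of a mirror, the only components of $T$ that could have unbounded norm are those with output $\partial_z$ and all inputs in the $y$-directions. Their coefficients are odd in $z$, so their norm is $O(|z|^{1-\kappa})$. Thus $|T|$ is bounded near such a point. Off the mirrors $|T|$ is plurisubharmonic, since $T$ is a holomorphic section of a flat unitary bundle.

Fix a small vector $w$ lying in no mirror of $W_p$. For generic $x$ near $0$, the disc $\{x+tw:|t|\le1\}$ meets the mirrors only in generic points. Its boundary lies in a fixed compact set disjoint from the mirrors. On that set $|T|$ is bounded uniformly in $\kappa$, and the maximum principle gives the same bound at $x$.
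\end{proof}

\begin{lem}\label{lem:completion}
Away from its apex, $X_\kappa$ is locally isometric to spaces of the form $\C^k\times\prod_iX_{i,\kappa}$, where the $W_i$ have smaller rank than $W$. The space $L_\kappa$ is simply connected.
\end{lem}

\begin{proof}
By \eqref{eq:local} and induction on the rank, the completion of $(M,h)$ is $V$. Let $U$ be a small ball around $p$. The linear projection $M\to\prod_i M_i$ restricts to a homotopy equivalence on $U\cap M$, so $\pi_1(U\cap M)$ injects into $\pi_1(M)$. The components of the preimage of $U\cap M$ in the universal cover are therefore simply connected. Now \eqref{eq:local} gives the first assertion.

In particular, $L_\kappa$ has a basis of contractible open sets whose regular parts are connected and dense. So every loop is homotopic into the regular part of $L_\kappa$, which is simply connected.
\end{proof}

\section{Bounding the variation of the metric}\label{sec:ineq}

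\subsection{A sharp inequality}
\begin{prop}\label{prop:ineq}
For $0\le\kappa<\kappa_*$ and every $v\in TM$, we have $|\psi(v,v)|\le\dfrac ca\,h(v,v)$.
\end{prop}

\begin{proof}
In rank one, equality holds by \eqref{eq:psi}. So let $\dim V\ge2$, and let $v$ be based at $x$. By continuity we may assume that $\kappa>0$, that $v\in M$, and that the line $t\mapsto x+tv$ meets the mirrors at distinct points $t_H$. We restrict $N$, $e$ and $h$ to this line. Then:
\begin{itemize}
\item near $t_H$, we have $h\ge h_0/C$ and $N=f_1+|t-t_H|^{2-2\kappa}f_2$ with $f_1,f_2$ smooth;
\item near $\infty$, the form $h$ is comparable to $|t|^{2a-2}h_0$, and $|t|^{-2a}N$ is smooth.
\end{itemize}
So $\cR N$ is smooth away from the points $t_H$. At $t_H$ it has a conormal singularity of order $|s-t_H|^{-2\kappa-2a}$. Since $\kappa+a=1-\kappa(c-1)<1$, the distribution $\cR N$ is an integrable function.

We claim that $\cR N(s)\le0$ for $s\notin\{t_H\}$. Granting this, \eqref{eq:inv} gives
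\[
N(t)=\int|t-s|^{2a}m(s)\,d^2s\qquad\text{with }m\ge0.
\]
The function $f=|t-s|^{2a}$ satisfies $|\partial_t^2f|=\frac{1-a}a\,\partial_t\bar\partial_tf$, and these derivatives are locally integrable. Hence $|\partial_t^2N|\le\frac{\kappa c}a\,\partial_t\bar\partial_tN$ at $t=0$. By \eqref{eq:hess} this is the proposition.

It remains to prove the claim. On $\Omega=\C\setminus(\{t_H\}\cup\{s\})$, consider the flat unitary line bundle in which $(t-s)^{-a}$ is a single-valued section, of norm $|t-s|^{-a}$. Let $\mathcal E$ be its tensor product with the restriction of $(TM,\nabla,h)$. For square integrable $\mathcal E$-valued $1$-forms put
\[
I(\beta)=\frac i2\int_\Omega h(\beta\wedge\bar\beta)=\|\beta^{1,0}\|^2-\|\beta^{0,1}\|^2 .
\]

\medskip\noindent
\underline{Step 1: $\cR N(s)=I(\theta')$ for a smooth closed $L^2$ form $\theta'$.}
The form $\theta=e(t)\,(t-s)^{-2-a}\,dt$ is closed, and it is square integrable away from $s$. The number $\cR N(s)$ is the finite part of $\frac i2\int h(\theta\wedge\bar\theta)$.

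Since $a\notin\mathbb Z$, termwise integration in a parallel frame gives $\theta=d\zeta$ near $s$, where $\zeta$ is $(t-s)^{-1-a}$ times a holomorphic function. Let $\chi$ be a cutoff function equal to $1$ near $s$, and put $\theta'=\theta-d(\chi\zeta)$. By Stokes' theorem, the integral for $\theta$ over $|t-s|>\eps$ differs from $I(\theta')$ by a multiple of $\oint_{|t-s|=\eps}h(\zeta,d\zeta)$. This is a series in the powers $\eps^{2j-2-2a}$, $j\ge0$, so it has no constant term.

\medskip\noindent
\underline{Step 2: there is no nonzero holomorphic $L^2$ form with values in $\mathcal E$.}
Such a form is $w(t)(t-s)^{-a}dt$, with $w:\Omega\to V$ holomorphic. Near $s$ and near each $t_H$, its norm is at least a constant times the $h_0$-norm of $w$. So $w$ is locally square integrable and extends to an entire function. At infinity the $L^2$ condition says that $\int h_0(w,w)|t|^{-2}d^2t$ converges. Hence $w=0$.

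\medskip\noindent
\underline{Step 3: $I(\theta')\le0$.}
An $L^2$ form of type $(1,0)$ which is orthogonal to $(d\sigma)^{1,0}$ for all $\sigma\in C_c^\infty(\Omega,\mathcal E)$ is weakly closed, hence holomorphic. By Step 2 it vanishes. So there are $\sigma_n\in C_c^\infty(\Omega,\mathcal E)$ with $\|(\theta'-d\sigma_n)^{1,0}\|\to0$. As $\theta'$ is closed, Stokes' theorem gives
\[
I(\theta')=I(\theta'-d\sigma_n)\le\|(\theta'-d\sigma_n)^{1,0}\|^2\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{A uniform bound in the horizontal directions}
The constant $c/a$ blows up at $\kappa_*$. This is caused only by the complex line spanned by $e$.

\begin{prop}\label{prop:horizontal}
There is $C$, depending only on $W$, such that $|\psi(v,v)|\le C\,h(v,v)$ whenever $0\le\kappa<\kappa_*$ and $h(v,e)=0$.
\end{prop}

\begin{proof}
We may assume $\dim V\ge2$. By Proposition~\ref{prop:ineq}, scaling and compactness, it suffices to treat $\kappa$ near $\kappa_*$ and base points near some $p\ne0$. We use the coordinates of Section~\ref{sec:local}.

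Since $q(\cdot,p)$ vanishes at $\kappa_*$, it is $O(a)$. So \eqref{eq:local} gives
\begin{equation}\label{eq:two}
|h(w,e)|\le C|w|,\qquad N=q(p,p)/a^2+O(1).
\end{equation}
We claim that $N\ge1/(Ca)$. On $M$, the function $aN=h(x,x)/a$ extends analytically to $\kappa_*$. Its differential $2\re h(\cdot,x)$ tends to zero, so its limit is a constant $n_*\ge0$. By \eqref{eq:two}, $n_*=\lim q(p,p)/a$ for every $p$. Suppose $n_*=0$. Then $N$ itself extends to $\kappa_*$, and it is bounded near each point of $V\setminus\{0\}$. Its limit is a bounded plurisubharmonic function on the complement of the mirrors in $\mathbb P(V)$, hence a constant. But the Levi form of the limit is $h_{\kappa_*}\neq0$. So $n_*>0$, and the claim follows.

Next, \eqref{eq:psi} and \eqref{eq:dotN} give
\[
\psi(w,w)=\sum_i\lambda_i\psi_i(w_i,w_i)-h(\nabla^2Z(w,w),e).
\]
The first term is $O(|w|^2)$ by Proposition~\ref{prop:ineq} for $W_i$, because $\kappa_*c_i<1$. The second is $O(|w|^2)$ by Lemma~\ref{lem:bounded} and \eqref{eq:two}.

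Fix a complement of $\C p$ in $V_0$. Every $v$ orthogonal to $e$ can be written as $v=w-\frac{h(w,e)}Ne$, where the $V_0$-component of $w$ lies in this complement. For such $w$ we have $h(w,w)\ge|w|^2/C$. Using \eqref{eq:psi}, we get
\begin{align*}
h(v,v)&=h(w,w)-|h(w,e)|^2/N\ \ge\ (C^{-1}-Ca)|w|^2,\\
\psi(v,v)&=\psi(w,w)-\frac{c}{aN}\,h(w,e)^2=O(|w|^2).
\end{align*}
This proves the proposition for small $a$.
\end{proof}

\section{Shrinking the links}\label{sec:shrink}

\subsection{The isotopy}
Consider on $M$ the $W$-invariant vector field $\xi=-\frac14\grad\dot N$, where the gradient is taken for $\re h_\kappa$. We regard $\kappa$ as time.

By \eqref{eq:hess}, $\dot h(v,v)=\partial_v\bar\partial_v\dot N$. The Lie derivative of the metric along $\xi$ is $-\frac12\operatorname{Hess}\dot N$, whose value on $v$ is $-\partial_v\bar\partial_v\dot N-\re\nabla^{2,0}\dot N(v,v)$. The Hermitian terms cancel. So \eqref{eq:psi} shows that a tangent vector $v$ carried by the flow satisfies the first of the equations
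\begin{equation}\label{eq:flow}
\frac d{d\kappa}h(v,v)=\re\psi(v,v),\qquad \frac d{d\kappa}N=\frac caN .
\end{equation}
For the second, view $x$ and $e$ as real vector fields. Differentiating $x\cdot N=2aN$ in $\kappa$ gives $e\cdot\dot N=2\dot N-\frac{2c}aN$. Since $\grad N=2e$, we get $\xi\cdot N=-\dot N+\frac caN$.

\begin{lem}\label{lem:complete}
Every trajectory of $\xi$ in $M$ is defined on all of $[0,\kappa_*)$.
\end{lem}

\begin{proof}
We induct on the rank. In rank one $\xi$ is radial, and the lemma follows from \eqref{eq:flow}. In general, fix a compact subinterval of $[0,\kappa_*)$. Let $\delta$ be the $h_\kappa$-distance to the mirrors. By \eqref{eq:flow}, a trajectory stays in a compact subset of $V\setminus\{0\}$. So it suffices to show that $\log\delta$ changes at a bounded rate along trajectories near each point $p\neq0$ of a mirror.

We use the moving coordinates $F_\kappa$ at $p$, in which a trajectory has velocity $Z+\xi$. The gradient of $2\re h(Z,e)$ is $2Z+2(\nabla Z)^*e$. By \eqref{eq:local} and \eqref{eq:dotN}, the velocity is $\sum_i\xi_i+\eta$, where
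\[
\eta=\eta_0(y)-\frac12\sum_i\frac{\dot\lambda_i}{\lambda_i}e_i+\frac12\bigl(Z-(\nabla Z)^*e\bigr)
\]
and $\eta_0$ is an affine vector field on $V_0$. The field $\eta$ is $W_p$-invariant, and $\nabla\eta$ is bounded by Lemma~\ref{lem:bounded}.

By induction the flow of $\xi_i$ is complete. By \eqref{eq:flow} and Proposition~\ref{prop:ineq}, it distorts lengths at a bounded rate. Hence it changes the logarithm of the distance $\delta_i$ to the mirrors of $W_i$ at a bounded rate. As $\delta=\min_i\sqrt{\lambda_i}\,\delta_i$ near $p$, it remains to show that the one-sided derivatives of $\delta$ along $\pm\eta$ are $O(\delta)$.

By the first variation formula, each of these derivatives has the form $\pm\re h(\eta,\sigma'(0))$, for a shortest unit speed segment $\sigma$ from the given point to the mirrors. Along $\sigma$, the function $\re h(\eta,\sigma')$ varies by at most $C\delta$. So it is enough to see that it tends to $0$ at the far end of $\sigma$.

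Use the product structure \eqref{eq:local} at that endpoint. The segment is radial in the cone factors. At the point of $\sigma$ at distance $t$ from the end, the local holonomy group, taken modulo the stabilizer of the endpoint, is generated by loops of length $O(t)$. Each of them therefore moves $\eta$ by $O(t)$. This group fixes no nonzero vector in the cone factors. Hence the component of $\eta$ in these factors is $O(t)$, as required.
\end{proof}

\begin{prop}\label{prop:shrink}
The spaces $L_\kappa$ can be identified with a single space $L$ carrying metrics $d_\kappa$, in such a way that for $0\le\kappa\le\kappa'<\kappa_*$,
\[
\frac{a(\kappa')}{a(\kappa)}\,d_\kappa\le d_{\kappa'}\le d_\kappa,\qquad d_\kappa\le C\sqrt{a(\kappa)}\;d_0 .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:complete} and \eqref{eq:flow}, the flow identifies the hypersurfaces $\{N_\kappa=1/a\}$. The metric of the link on such a hypersurface is $h/N$. For a tangent vector $v$ carried by the flow,
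\[
\frac d{d\kappa}\log\frac{h(v,v)}N=\frac{\re\psi(v,v)}{h(v,v)}-\frac ca .
\]
By Proposition~\ref{prop:ineq}, this lies in $[-2c/a,0]$.

Now write $v=b\,ie+v'$ with $b$ real and $h(v',e)=0$. By \eqref{eq:psi}, $\psi(v,v)=-\frac cab^2N+\psi(v',v')$. So Proposition~\ref{prop:horizontal} bounds the same derivative above by $C-c/a$. Since $\frac d{d\kappa}\log a=-c/a$, integration gives the three inequalities for lengths of tangent vectors. They pass to the universal covers and their completions.
\end{proof}

\subsection{Curvature and fillings}
\begin{thm}\label{thm:link}
Let $W$ be finite and irreducible.
\begin{enumerate}
\item For $0\le\kappa<\kappa_*$, the space $L_\kappa$ is $\CAT(1)$ and $X_\kappa$ is $\CAT(0)$.
\item The space $L_0$ is polynomially connected.
\end{enumerate}
\end{thm}

\begin{proof}
For (1) we induct on the rank; in rank one $L_\kappa$ is a line. By induction and Lemma~\ref{lem:completion}, every $(L,d_\kappa)$ is locally $\CAT(1)$. Fix $\kappa_0$ and a loop $\gamma$ of $d_{\kappa_0}$-length $\ell<2\pi$. Let $J$ be the set of $\kappa\in[\kappa_0,\kappa_*)$ for which $\gamma$ is shrinkable with respect to $d_\kappa$. By Theorem~\ref{thm:bow}(2), we need to show that $\kappa_0\in J$.

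Since $L$ is simply connected, $\gamma$ is null-homotopic. After replacing the homotopy by a piecewise geodesic one, its loops have bounded length. By the last inequality of Proposition~\ref{prop:shrink}, $J$ contains all $\kappa$ close to $\kappa_*$.

Let $\kappa'\in J$. As $d_{\kappa'}\le d_{\kappa_0}$, the loop $\gamma$ has $d_{\kappa'}$-length at most $\ell$. By Theorem~\ref{thm:bow}(1), it is null-homotopic through loops of $d_{\kappa'}$-length at most $\ell$. So $J$ contains every $\kappa\in[\kappa_0,\kappa']$ with $a(\kappa)/a(\kappa')<2\pi/\ell$. The ratio $2\pi/\ell>1$ does not depend on $\kappa'$. Hence finitely many such steps reach $\kappa_0$.

For (2), let $f:S^k\to(L,d_0)$ be $\Lambda$-Lipschitz with $\Lambda\ge1$. Choose $\kappa$ with $a=(C\Lambda)^{-2}$, for $C$ so large that $f$ is $\frac14$-Lipschitz for $d_\kappa$. The image then has diameter less than $\pi/2$ in the $\CAT(1)$ space $(L,d_\kappa)$. Coning along geodesics to one of its points extends $f$ over the ball, with $d_\kappa$-Lipschitz constant bounded by an absolute constant. Since $d_0\le d_\kappa/a$, the extension is $C\Lambda^2$-Lipschitz for $d_0$.
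\end{proof}

\section{Filling spheres for arbitrary Artin groups}\label{sec:fill}
Now $(W,S)$ is arbitrary. For a finite parabolic subgroup $Q$, let $M_Q$ be its mirror complement in $V_Q=V_Q^{\mathbb R}\otimes\C$. Let $X_Q$ be the completed universal cover of $M_Q$ for the Euclidean metric, and let $L_Q$ be its link. The space $X_Q$ is the product of the cones $X_0$ of the irreducible factors of $Q$, so it is $\CAT(0)$ by Theorem~\ref{thm:link}.

\subsection{A $\CAT(0)$ space with product tubes}
Let $W$ act diagonally on $Y=\Sigma\times\Sigma$. The \emph{mirrors} of $Y$ are the fixed sets $Y^r$ of the reflections $r$. Let $Y^\circ$ be their complement. Let $X$ be the metric completion of the universal cover of $Y^\circ$, with projection $\pi:X\to Y$. By (D1), the $r_0$-neighborhood of the fixed set $Y^Q$ is $Y^Q\times B_Q(r_0)$, where $B_Q(r_0)$ is a ball in $V_Q$.

\begin{lem}\label{lem:tube}
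Let $O\subset Y^Q$ be open and connected, and let $\delta\le r_0$. Suppose that every reflection whose mirror meets $O\times B_Q(\delta)$ either lies in $Q$ or commutes with $Q$. Then:
\begin{enumerate}
\item each component of $\pi^{-1}(O\times B_Q(\delta))$ is the product of some space with the $\delta$-ball around the apex of $X_Q$, and its metric is locally the product metric;
\item the action of $\pi_1(M_Q)$ on the second factor extends to an isometric action on $X$ that commutes with $\pi$ and is trivial on $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
By assumption, the part of $O\times B_Q(\delta)$ lying in $Y^\circ$ is a product $O^\circ\times(B_Q(\delta)\cap M_Q)$. By (D2), the formula $(x,y)\mapsto j_Q(x)+ij_Q(y)$ defines a map $Y^\circ\to M_Q$. On the above product, this map is linearly homotopic to the second projection within $M_Q$. Indeed, the roots of $Q$ take the same signs on the real parts of the two maps, and likewise on the imaginary parts.

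Hence the kernel of $\pi_1(O^\circ)\times\pi_1(M_Q)\to\pi_1(Y^\circ)$ lies in the first factor. So each component of the preimage of the product is a cover of $O^\circ$ times the universal cover of $B_Q(\delta)\cap M_Q$. Completing gives (1). The deck transformations in the image of $\pi_1(M_Q)$ give (2).
\end{proof}

\begin{cor}\label{cor:cat}
The space $X$ is $\CAT(0)$.
\end{cor}

\begin{proof}
Take a point of $Y$, with stabilizer $Q$. Apply Lemma~\ref{lem:tube} to a small ball $O$ around it in $Y^Q$, with $\delta$ small. Then $O^\circ=O$ is convex, so $X$ is locally a product of two $\CAT(0)$ spaces. It is simply connected by the argument in Lemma~\ref{lem:completion}. The Cartan--Hadamard theorem now applies.
\end{proof}

\subsection{Fillings in the thick part}
For $\eps>0$, let $X^\eps$ be the set of points of $X$ whose image in $Y$ has distance at least $\eps$ from every mirror.

\begin{prop}\label{prop:thick}
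For each $k\ge1$ and $\eps>0$ there are $\eps'>0$ and a polynomial $\mathsf P$ such that every $\Lambda$-Lipschitz map $f:S^k\to X^\eps$ extends to a $\mathsf P(\Lambda)$-Lipschitz map $B^{k+1}\to X^{\eps'}$.
\end{prop}

\begin{proof}
We may replace the ball by a cube $B$.

\medskip\noindent
\underline{Step 1: ordering the strata.}
Let $W'$ be a torsion-free normal subgroup of finite index in $W$. The nontrivial irreducible finite parabolic subgroups of $W$ form finitely many $W'$-conjugacy classes. List them as $\cQ_1,\dots,\cQ_m$ in order of non-increasing rank.

Two members of one class have the same image in $W/W'$, and finite subgroups inject into $W/W'$. So distinct members of a class have no common fixed point. Their fixed sets in $\Sigma$ are disjoint subcomplexes of the barycentric subdivision. After decreasing $r_0$, we may assume that their fixed sets in $Y$ are more than $2r_0$ apart.

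We construct extensions $u_0,\dots,u_m:B\to X$ of $f$, with Lipschitz constants polynomial in $\Lambda$. We require that $\pi u_j$ stays at distance at least $\eps_j>0$ from $Y^Q$ for all $Q\in\cQ_1\cup\dots\cup\cQ_j$, where $\eps_j\le\eps$ does not depend on $f$. Every reflection generates a member of some class, so $u_m$ will prove the proposition. By Corollary~\ref{cor:cat}, we can take for $u_0$ the geodesic cone on $f$, and put $\eps_0=\eps$.

\medskip\noindent
\underline{Step 2: choosing the tubes.}
Suppose that $u=u_{j-1}$ is given and is $\Lambda_1$-Lipschitz, with $\Lambda_1\geq1$. Choose $\delta<\frac1{10}\min(r_0,\eps_{j-1})$ with the following property: if $Q\in\cQ_j$ and a point of $Y^Q$ is within $3\delta$ of a mirror $Y^r$, then it is within $\eps_{j-1}/2$ of $Y^Q\cap Y^r$. This is possible because $W$ acts properly and cocompactly on each factor $\Sigma$.

If such an $r$ neither lies in $Q$ nor commutes with $Q$, then $Y^Q\cap Y^r=Y^{Q'}$ for an irreducible finite parabolic subgroup $Q'$ of larger rank. This $Q'$ belongs to an earlier class. Consider the set of points of $Y^Q$ at distance more than $\eps_{j-1}/2$ from all fixed sets of earlier classes. It follows that Lemma~\ref{lem:tube} applies, with radius $3\delta$, to each component of this set.

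Triangulate $B$ regularly, with simplices of diameter comparable to, and at most, $\delta/(10\Lambda_1)$. There are $O(\Lambda_1^{k+1})$ simplices. Let $K$ be the full subcomplex on the vertices that $\pi u$ sends within $\delta$ of some $Y^Q$ with $Q\in\cQ_j$. Let $U$ be the derived neighborhood of $K$. It is a compact PL manifold with boundary, contained in the interior of $B$. The map $\pi u$ sends $U$ within $1.1\delta$ of these fixed sets. It sends the complement of the interior of $U$ at distance at least $0.9\delta$ from them.

\medskip\noindent
\underline{Step 3: changing the normal direction.}
Let $U'$ be a component of $U$. The map $u$ sends $U'$ into a single product given by Lemma~\ref{lem:tube}. So on $U'$ we can write $u=(z,\zeta)$, with $\zeta$ taking values in $X_Q$. On $\partial U'$, write $\zeta=|\zeta|\,\nu$ with $\nu\in L_Q$. Since $|\zeta|\ge0.9\delta$ there, the image under $\nu$ of each simplex of $\partial U'$ has bounded diameter. So the image of each component of $\partial U'$ has diameter $O(\Lambda_1^{k+1})$.

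One component of $\partial U'$ is outermost. Each of the others bounds a hole $D$, that is, the closure of a bounded complementary component of $U'$. The quotient $L_Q/\pi_1(M_Q)$ is a unit sphere. So we can choose $\gamma_D\in\pi_1(M_Q)$ such that $\gamma_D\nu(\partial D)$ comes within distance $\pi$ of the image of the outer boundary. Replace $u$ by $\gamma_Du$ on $D$, using Lemma~\ref{lem:tube}(2). This changes neither $\pi u$ nor the Lipschitz constant on $D$. On $\partial D$ it fixes $z$ and $|\zeta|$, and replaces $\nu$ by $\gamma_D\nu$.

Now the whole set $\nu(\partial U')$ has diameter $O(\Lambda_1^{k+1})$. Send the interior vertices of $U'$ to a point of this set. Then extend $\nu$ over the remaining simplices of $U'$ by increasing dimension, using Theorem~\ref{thm:link}(2). We get a map $\nu':U'\to L_Q$ whose Lipschitz constant on each simplex is polynomial in $\Lambda_1$. On $U'$, replace $u$ by
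\[
\bigl(z,\ \max(|\zeta|,0.9\delta)\,\nu'\bigr).
\]
This agrees with $u$ on the outer boundary, and with $\gamma_Du$ on each $\partial D$.

Perform this change for all components of $U$, treating those inside the holes of $U'$ before $U'$. Call the result $u_j$. It extends $f$. Its Lipschitz constant is polynomial in $\Lambda_1$ on each simplex, hence on $B$. The map $\pi u_j$ stays at distance at least $0.9\delta$ from the fixed sets of $\cQ_j$. It differs from $\pi u$ by at most $3\delta$, so it stays at distance at least $\eps_{j-1}-3\delta$ from the earlier ones. Thus we can take $\eps_j=0.9\delta$.
\end{proof}

\subsection{Back to the Salvetti complex}
The group $W$ need not act cocompactly on the thick part of $Y$. We therefore compare $Y^\circ$ with $\od$ by explicit maps.

\begin{lem}\label{lem:compare}
There are $W$-equivariant maps $\iota:\od\to Y^\circ$ and $\rho:Y^\circ\to\od$ such that:
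\begin{enumerate}
\item $\iota$ is Lipschitz, and its image has positive distance from the mirrors;
\item for each $\eps>0$, the map $\rho$ is locally Lipschitz with a uniform constant on the set of points at distance at least $\eps$ from the mirrors;
\item $\rho\iota$ is homotopic to the identity by a Lipschitz homotopy.
\end{enumerate}
\end{lem}

\begin{proof}
Write $b_\tau$ for the barycenter of a cell $\tau$ of $\Sigma$. Consider a point of $\od$ with positive barycentric coordinates $t_0,\dots,t_n$ on a chain $(\tau_0,g_0)<\dots<(\tau_n,g_n)$. Let $\iota$ send it to
\[
(x,y)=\Bigl(\sum t_ig_i,\ \sum t_ib_{\tau_i}\Bigr),
\]
computed in the convex cell $\tau_n$. The walls through $y$ are the walls of $\tau_0$. All the $g_i$ lie on one side of each such wall, so $x$ lies on none of them, and $g(\tau_0,x)=g_0$. Thus $\iota$ takes values in $Y^\circ$. As $\od/W$ is compact, (1) follows.

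For $y\in\Sigma$, let $t_\tau(y)$ be its coordinates in the barycentric subdivision. Let $\phi_\tau(x)$ be the minimum of $1$ and the distances from $x$ to the walls of $\tau$. The pairs $(\tau,g(\tau,x))$ with $t_\tau(y)\phi_\tau(x)>0$ form a chain. Let $\rho(x,y)$ be the point of $\od$ whose coordinates on this chain are proportional to $t_\tau(y)\phi_\tau(x)$.

These weights are Lipschitz functions. So for (2), and to see that $\rho$ is defined on all of $Y^\circ$, it suffices to bound their sum from below. Let $(x,y)$ be at distance at least $\eps$ from the mirrors. For a small $t>0$, let $\tau$ be the smallest cell with $t_\tau(y)\ge t$. Then $y$ is within $Ct$ of each wall of $\tau$. If $Ct\le\eps/2$, then $x$ has distance at least $\eps/2$ from these walls. So the weight of $\tau$ is at least $t\min(1,\eps/2)$.

Finally, assign to each simplex of $\od$ the subcomplex spanned by the pairs greater than or equal to its least vertex. These subcomplexes are cones. By the first paragraph, they carry both $\rho\iota$ and the identity. So the two maps are equivariantly homotopic. They descend to Lipschitz maps of the finite complex $\od/W$, so the homotopy can be taken to be Lipschitz.
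\end{proof}

\begin{thm}\label{thm:main}
For every Artin group, $\tSal$ is polynomially connected.
\end{thm}

\begin{proof}
The case $k=0$ is clear, since $\tSal$ is a geodesic space. As $\tSal$ is the universal cover of $\od$, the maps and the homotopy of Lemma~\ref{lem:compare} lift to the universal covers. We keep their names.

Let $f:S^k\to\tSal$ be $\Lambda$-Lipschitz, with $k\ge1$. Then $\iota f$ is a $C\Lambda$-Lipschitz map to some $X^\eps$, where $\eps$ does not depend on $f$. By Proposition~\ref{prop:thick}, it extends to a map $u:B^{k+1}\to X^{\eps'}$ with Lipschitz constant polynomial in $\Lambda$. By Lemma~\ref{lem:compare}(2), $\rho u$ is an extension of $\rho\iota f$ with a bound of the same kind. Attaching a collar on which we use the homotopy from $\rho\iota f$ to $f$ gives the required extension of $f$.
\end{proof}

\begin{cor}\label{cor:dehn}
The Dehn function of every Artin group is bounded above by a polynomial.
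\end{cor}

\begin{proof}
A trivial word of length $n$ gives a $Cn$-Lipschitz loop in $\tSal$. By Theorem~\ref{thm:main}, it bounds a $\mathsf P(n)$-Lipschitz disc. Triangulate the disc by $O(\mathsf P(n)^2)$ triangles whose images have small diameter. Since $A$ acts cocompactly on $\tSal$, cellular approximation replaces each triangle by a bounded number of relations.
\end{proof}

\end{document}
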